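# Characters of unipotent representations of a split $p$-adic group and the nonabelian Fourier transform

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $G$ be a split simple adjoint group over a nonarchimedean local field. We give a closed formula, in terms of Springer fibres, for the characters of all standard unipotent representations at compact very regular elements. It proves a conjecture of Kim and Lusztig and extends it to all types and all unipotent classes. More generally, we show that on every parahoric subgroup Lusztig's Fourier transform corresponds to interchanging two commuting elements of the dual group.

## 1. Introduction

**1.1.** Let $G$ be a split simple adjoint group over a nonarchimedean local field $K$ with residue field $\mathbf F_q$, and let $G^*$ be its complex dual group. Kim and Lusztig [KL, 4.6] wrote the character $\phi_V$ of a unipotent representation at a compact very regular element as a sum of multiplicities in a Deligne–Lusztig character. To evaluate that sum one must first decompose a module over a Hecke algebra with possibly unequal parameters. For $G_2,F_4,E_8$ and distinguished unipotent classes they conjectured a closed formula [KL, 5.2(a)].

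A *triple* $\xi=(u,s,h)$ consists of commuting elements of $G^*$, with $u$ unipotent and $s,h$ semisimple. Let $A(su)$ be the component group of the centralizer of $su$, modulo the centre $Z$ of $G^*$. For $\rho\in\operatorname{Irr}A(su)$ let $V_{u,s,\rho}$ be the standard unipotent representation of [L4], normalized to be irreducible and tempered for compact $s$. Put
$$\Pi(\xi)=\sum_\rho \operatorname{tr}(h^{-1},\rho)V_{u,s,\rho},\qquad \xi^*=(u,h,s).$$
We show (Theorem 5.1) that, for every parahoric subgroup $P$, the Fourier transform of $P/U_P$ takes $\Pi(\xi)^{U_P}$ to $\Pi(\xi^*)^{U_P}$. It follows that on compact very regular elements the character of $\Pi(u,s,h)$ is given by the ordinary Springer representations of the centralizer of $h$. This contains the conjecture of [KL]. There is no condition on $K$.

The interchange $\xi\mapsto\xi^*$ goes back to Mœglin and Waldspurger [MW], [W1], who treated $SO_{2n+1}$. Its compatibility with the Fourier transform was conjectured in general in [C], [ACR1], and for nonelliptic triples in [ACR2]. It was known in type $A$, for $Sp_4$ and for $G_2$; see [CO], [ACR1], [ACR2]. For exceptional groups Ciubotaru [C] proved it when $\xi$ is elliptic and $P$ is hyperspecial, and we use his theorem. The new cases are the types $C_n$ and $D_n$, and the remaining parahoric subgroups and triples in types $F_4,E_6,E_7,E_8$.

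For classical groups (§3) we realize the interchange as a rotation of four free fermions. For exceptional groups (§4) the Plancherel formula confines a possible error to a very small space, and an orthogonality argument shows that it vanishes.

**1.2.** *Notation.* Let $T^*\subset G^*$ be a maximal torus, with character group $Y$ and Weyl group $\bar W$. Let $W=Y\rtimes\bar W$, and let $W'\subset W$ be the affine Weyl group. A proper subset $H$ of its simple reflections gives a finite subgroup $W_H$ and a parahoric subgroup $P_H$ with prounipotent radical $U_H$.

Let $\mathcal U_H$ be the span of the unipotent characters of $P_H/U_H$, and put $r_H(\xi)=\Pi(\xi)^{U_H}\in\mathcal U_H$. We extend $\Pi$, $r_H$ and $*$ linearly to formal combinations of triples. We identify the span of the principal series in $\mathcal U_H$ with the class functions on $W_H$, and write $p$ for the orthogonal projection onto it. Let $F$ be Lusztig's Fourier transform [L1, 4.23], normalized as in [C]. It is a unitary involution preserving each family, and $(pFf)(w)=(f,R_w)$, where $R_w$ is the Deligne–Lusztig character.

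For a unipotent element $u$ of a reductive group, $\mathcal B_u$ is its Springer fibre and $d_u=\dim\mathcal B_u$. The Weyl group acts trivially on $H^0(\mathcal B_u)$. For $s\in T^*$ the centralizer $G_s^*$ is connected; let $\bar W_s$ be its Weyl group. For $w=y\bar w\in W'$ of finite order put
$$b(u,s,h)(w)=\frac{\operatorname{sgn}(\bar w)}{|\bar W_s|}\sum_{x\in\bar W,\ x\bar wx^{-1}\in\bar W_s}(xy)(s)\ \operatorname{tr}\bigl(h\cdot x\bar wx^{-1},H^*(\mathcal B_u^{G_s^*})\bigr).$$
This is extended to all triples by conjugation. We shall consider two assertions, each for all triples $\xi$:
$$(F_H)\quad Fr_H(\xi)=r_H(\xi^*),\qquad\qquad (U_H)\quad pFr_H(\xi)=p\,r_H(\xi^*).$$
We write $(F)$, $(U)$ when they hold for all $H$.

## 2. Recollections on unipotent representations

**2.1.** Let $u$ be a unipotent element of a connected complex reductive group, and let $\rho$ be an irreducible representation of its component group $A$. The generalized Springer correspondence [L2] attaches to $(u,\rho)$ a series $(L,\mathcal F)$ and an irreducible representation $E(u,\rho)$ of the relative Weyl group $W_L$. Let $\mathcal K$ be the complex induced from $(L,\mathcal F)$. Its stalks lie in degrees of one parity [L3, 24.8]. Let $Q(u,\rho)$ be the multiplicity space of $\rho$ in its total stalk at $u$. Then:

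(a) $Q(u,\rho)$ is $E(u,\rho)$ plus a sum of modules $E(u',\rho')$ with $u'>u$ in the closure order.

Suppose the group is semisimple, and put $\{f,f'\}=|W_L|^{-1}\sum_w\det(1-w)f(w)\overline{f'(w)}$. By [R2], [W2]:

(b) $\{Q(u,\rho),Q(u',\rho')\}=0$ if $u,u'$ are not conjugate. For $u=u'$ it is $|A|^{-1}\sum_a\det(1-a)\operatorname{tr}(a,\rho)\overline{\operatorname{tr}(a,\rho')}$, where $A$ acts on a Cartan subalgebra of the reductive centralizer of $u$.

We call $u$ *quasi-distinguished* if some $\det(1-a)$ is nonzero.

**2.2.** A *cuspidal datum* $(s,L,\mathcal F)$ consists of a semisimple $s$ and a series of $G_s^*$ on which $Z$ acts trivially. Multiply $s$ by the connected centre of $L$ and pass to conjugacy classes under the centralizer of that centre. This gives a torus $\mathcal T$ with an action of a finite group $W_{\mathcal T}$; the stabilizer of the given point is $W_L$. Lusztig [L4] matches the conjugacy classes of these tori with the unipotent Bernstein components. He identifies the Hecke algebra of a component with a deformation of $\mathcal O(\mathcal T)\rtimes W_{\mathcal T}$. We use the following properties of the construction ([L4], [R1], [So]).

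(a) The Hecke module of $V_{u,s,\rho}$ lies in a flat family parametrized by $q^{1/2}>0$. At $q=1$ it has the composition factors of the module induced from the $\mathcal O(\mathcal T)\rtimes W_L$-module $\operatorname{sgn}\otimes Q(u,\rho)$, placed at $s$. Its restrictions to finite parabolic subgroups give the multiplicities in $V_{u,s,\rho}^{U_H}$ (see [KL, 3.6]), which are therefore independent of $K$.

(b) The construction applies to Levi subgroups, and Jacquet functors correspond to restriction to parabolic subalgebras. It is compatible with products and with passage to the adjoint group. Multiplying $s$ by a central element twists by an unramified character.

For exceptional groups we label the cuspidal data as in [C]. Exchanging the labels of $E_6[\theta^{\pm1}]$, or of the two cuspidal characters of $E_7$, does not affect $(U)$, since these pairs have the same multiplicities in every $R_w$.

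By (a), $p\,r_H(\xi)=b(\xi)|_{W_H}$. Moreover,

(c) $b(u,s,h)=b(u,s,sh)=b(u,s,h^{-1})=b(u,s^{-1},h)$.

The first equality holds because $s$ is central in $G_s^*$. The second holds because Springer representations and irreducible representations of Weyl groups are rational. The third follows by complex conjugation, since $w$ and $w^{-1}$ are conjugate in $W_H$.

**2.3.** Call $f\in\mathcal U_H$ *cuspidal* if its proper Harish-Chandra restrictions vanish. Equivalently, in each Harish-Chandra series, the corresponding function on the relative Weyl group is supported on elliptic elements. Let $f\mapsto\bar f$ be the orthogonal projection onto the cuspidal functions. Put
$$\langle x,x'\rangle=\sum_{H\text{ maximal}}\bigl(\overline{r_H(x)},\overline{r_H(x')}\bigr).$$
This is the sum of the Euler–Poincaré pairings of $\Pi(x)$ with the unramified twists of $\Pi(x')$; see [SS], [R2].

Let $\Gamma_u$ be a reductive centralizer of $u$ containing $s,h$. Call $\xi$ *elliptic* if the centralizer of $s,h$ in $\Gamma_u$ is finite. By [ACR1, Theorem 1.1], summed over central twists of $s$ and $h$:

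(a) $\langle\xi,\xi'\rangle=0$ unless both triples are elliptic and $u,u'$ are conjugate. If both are elliptic, $u=u'$ and $s',h'\in\Gamma_u$, then $|Z|\langle\xi,\xi'\rangle$ is the number of $g\in\Gamma_u$ with $gsg^{-1}\in Zs'$ and $ghg^{-1}\in Zh'$.

Thus $*$ preserves the form, and $\overline{r_H(\xi)}=0$ for $H$ maximal and $\xi$ nonelliptic.

**Lemma 2.4.** *Suppose that $(F)$, respectively $(U)$, holds for the simple adjoint factors of the proper Levi subgroups of $G$. Then $(F_H)$, respectively $(U_H)$, holds for $G$ whenever $H$ is not maximal.*

There is a proper Levi subgroup $M$ such that $P_H\cap M(K)$ has reductive quotient $P_H/U_H$. By [MP], $V^{U_H}$ is the corresponding space of invariants in the Jacquet module of $V$.

Let $\mathcal P$ be a conjugacy class of parabolic subgroups of $G^*$ with Levi factor $M^*$. Let $\mathcal P^\xi$ consist of its members containing $u,s,h$. Each such member $R$ gives a triple $\xi_R$ in $M^*$, up to conjugacy, and this class is a constructible function of $R$ with finitely many values. We show that
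$$r_H(\xi)=\int_{\mathcal P^\xi}r^M_H(\xi_R)\,d\chi(R),\tag{a}$$
where $\chi$ is the Euler characteristic.

By 2.2 and Mackey's formula, the Jacquet module of $\Pi(\xi)$ at $q=1$ is a sum over the $M^*$-classes of cuspidal data $(s',L,\mathcal F)$ of $M^*$ with $s'$ conjugate to $s$ in $G^*$. The classes of $s'$ index the components of the fixed point set $\mathcal P^s$. Fix one component $\mathcal P'$ and conjugate so that $s'=s$. Then $\mathcal P'$ is a partial flag variety of $G_s^*$ with Levi factor $M_s^*$.

The term of $(s,L,\mathcal F)$ is induced from the function $\operatorname{sgn}(w)\operatorname{tr}(h^{-1}w,\mathcal K_u)$ on $W_L^M$. By transitivity, $\mathcal K$ is induced from the complex $\mathcal K^M$ on $M_s^*$, compatibly with $W_L^M$ [L2, §8]. So $\mathcal K_u$ is the cohomology of $\mathcal P'^{\,u}$ with coefficients in the pullback of $\mathcal K^M$. The fixed point formula for $h$ gives
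$$\operatorname{tr}(h^{-1}w,\mathcal K_u)=\int_{\mathcal P'\cap\mathcal P^\xi}\operatorname{tr}(h_R^{-1}w,\mathcal K^M_{u_R})\,d\chi(R).$$
Summing over the series and over $\mathcal P'$ gives (a).

Since $\mathcal P^{\xi^*}=\mathcal P^\xi$ and $(\xi^*)_R=(\xi_R)^*$, the assertion for $M$ implies the assertion for $G$ at $H$. The centre of $M$ is a split torus, so 2.2(b) reduces $M$ to its simple adjoint factors. ∎

For a unipotent character $\sigma$ in the family of $E\in\operatorname{Irr}W_H$, put $a'(\sigma)=a'(E)=a(E\otimes\operatorname{sgn})$, where $a$ is Lusztig's function.

**Lemma 2.5.** *If $s$ is compact and $\sigma$ occurs in $V_{u,s,\rho}^{U_H}$, then $a'(\sigma)\le d_u$.*

By 2.2(a) we may let $q\to\infty$. Give the Iwahori subgroup volume $1$. The Plancherel formula gives
$$\dim\sigma/\operatorname{vol}(P_H)=\int (V^{U_H},\sigma)\,d\mu(V).$$
The left side has order $q^{-a'(\sigma)}$ by [L1].

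Our representation is a summand of one induced from a discrete series $\tau$ of a Levi subgroup $M$, with the same $u$. So $\sigma$ occurs in all representations induced from unitary unramified twists of $\tau$. By [FOS], the Plancherel density on this family is a constant independent of $q$ times the absolute value of the adjoint $\gamma$-factor. In our normalization it is comparable to $q^{-d_u}|L(1)/L(0)|$, where $L$ is the $L$-function on $\operatorname{Lie}G^*/\operatorname{Lie}Z_{M^*}$.

The last quotient tends to $|\det(1-s)|$ on $\operatorname{Lie}\Gamma_u/\operatorname{Lie}Z_{M^*}$, which is nonzero for a generic twist. Thus the family has mass at least $cq^{-d_u}$ for some $c>0$ and all large $q$. The integrand is nonnegative, so the lemma follows. ∎

## 3. Classical groups

**3.1.** A *symbol* is an ordered pair $S=(S^+,S^-)$ of finite subsets of $\mathbf N$; its defect is $d=|S^+|-|S^-|$. Take the symbols as an orthonormal basis of a vector space. Let $\psi_x^a$ add $x$ to $S^a$ with the sign $(-1)^{\#\{y\in S^a:\,y>x\}}$, giving $0$ if $x\in S^a$. Let $\iota$ exchange the rows, and let $\pi=(-1)^{\lfloor d/2\rfloor}$. With $E_n^{ab}=\sum_x\psi^a_x(\psi^b_{x+n})^*$, put
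$$\mathsf A_n=E_n^{++}+E_n^{--}\ \ (n>0),\qquad \mathsf B_n=E_n^{++}-E_n^{--},\quad \mathsf C_n=E_n^{+-}+E_n^{-+}\ \ (n\ge0).$$

Let $z_1>\dots>z_k$ be the entries occurring in only one row, with $z_j\in S^{a_j}$. Label $S$ by the signs $(-1)^{j-1}a_j$. The symbols with a given multiset of entries then span $(\mathbf C^2)^{\otimes k}$. Let $\Phi$ act there as the tensor power of $2^{-1/2}\left(\begin{smallmatrix}1&1\\1&-1\end{smallmatrix}\right)$. The operators $\mathsf A_n,\mathsf B_n,\mathsf C_n,\Phi$ commute with the usual shift of symbols, so they act on shift classes.

Let $[S]$ be the unipotent character of the unordered symbol, in type $B$ or $C$ for odd $d$ and in split type $D$ for $d\equiv0\bmod4$. For equal rows take the sum of the two characters (in rank $0$, the trivial character). Put $[S]=0$ for $d\equiv2\bmod4$. Lusztig's matrix [L1, 4.5, 4.6, 4.15] reads

(a) $F[v]=c\,[\tfrac12(1+\pi)\Phi v]$ when $\pi v=v$, with $c=\sqrt2$ for odd defect and $c=1$ for even defect.

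**Lemma 3.2.** *We have $\Phi\mathsf A_n=\mathsf A_n\Phi$ and $\Phi\mathsf B_n=\mathsf C_n\Phi$.*

Put $\theta^a_x=\psi^a_x\iota$. The $\psi$'s of one row anticommute, and those of different rows commute. Hence
$$\theta_x^a\theta_y^b+\theta_y^a\theta_x^b=\delta_{ab}(\theta_x^+\theta_y^++\theta_x^-\theta_y^-).$$
The algebra defined by these relations is spanned by products, in decreasing order of $x$, of factors $\theta_x^+$, $\theta_x^-$ or $(\theta_x^+)^2=(\theta_x^-)^2$. Applied to the empty symbol, these products give each symbol once, with the labels of 3.1. So the space of symbols is a free module of rank one.

The relations are invariant under $O_2$ acting on the upper indices, and $\Phi$ is the action of the matrix in 3.1. Thus conjugation by $\Phi$ transforms $(\theta_x^+,\theta_x^-)$ by that matrix. It does the same to the adjoints, since $\Phi$ is orthogonal. Now use $E_n^{ab}=\sum_x\theta_x^a(\theta^b_{x+n})^*$. ∎

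**3.3.** By the Murnaghan–Nakayama rule, Harish-Chandra restriction of the $[S]$ is described by products of the $\mathsf A_n$. On differences of two degenerate characters, and on their restrictions, $F$ is the identity. Therefore:

(a) In classical types $F$ commutes with Harish-Chandra restriction, and hence with $f\mapsto\bar f$.

Let $\Lambda$ be the ring of symmetric functions. We use plethystic notation, with $\Omega[X]=\exp\sum p_n/n$. A class function $f$ on a hyperoctahedral group is recorded on elliptic elements by $\sum_\mu f(w_\mu)p_\mu/z_\mu$, where $w_\mu$ has negative cycles of lengths $\mu$. Induction corresponds to multiplication.

Accordingly, send a symbol with bipartition $(\mu^+,\mu^-)$ to $s_{\mu^+}[X]s_{\mu^-}[-X]e^d$ in $\mathcal E=\bigoplus_{d\in\mathbf Z}\Lambda e^d$. The map $v\mapsto\overline{[v]}$ factors through $\mathcal E$ and is onto the cuspidal functions.

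Apply the boson–fermion correspondence [K, 14.10] to each row. It shows that $\mathsf B_n,\mathsf C_n$ descend to $\mathcal E$, that $\mathsf B_0=d$ and $\mathsf B_n=n\,\partial/\partial p_n$ for $n>0$, and that $\mathsf C_n$ is the coefficient of $z^{-n}$ in
$$f[X]e^d\longmapsto\sum_{a=\pm1}z^{ad+1}\,\Omega[2azX]\,f[X-a/z]\,e^{d+2a}.\tag{b}$$
These operators generate the action of $\mathfrak{sl}_2[t]$ on the two irreducible level one modules of $\widehat{\mathfrak{sl}}_2$, which are given by even and odd $d$ [K, 14.8].

Call a word $\omega$ in the $\mathsf B_n,\mathsf C_n$ *balanced* if it has an even number of letters of each kind. The $\mathsf B_n$ commute with $\pi$ and anticommute with $\iota$; for the $\mathsf C_n$ it is the other way round. So balanced words act on the span of the $[S]$. Let $\omega^\dagger$ be obtained by exchanging $\mathsf B$ and $\mathsf C$, and let $\operatorname{ev}$ take the component of rank $0$. By 3.1(a) and 3.2,

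(c) $\operatorname{ev}(\omega Ff)=\operatorname{ev}(\omega^\dagger f)$.

We show:

(d) The functionals $\operatorname{ev}\circ\,\omega$, with $\omega$ balanced, depend only on $\bar f$ and separate the cuspidal functions.

The first assertion follows from the descent to $\mathcal E$. Lift a nonzero cuspidal function to a vector of $\mathcal E$ fixed by $\pi$, and also by $\iota$ if the defect is even. By irreducibility, some word takes it to a nonzero vector of rank $0$. For even defect this vector is a multiple of $e^0$, which is fixed by $\iota$ and $\pi$, so the word is balanced. For odd defect, $\mathsf B_0$ and $\mathsf C_0$ are invertible on the span of $e^{\pm1}$, and we use them to balance the word. The result is then a nonzero multiple of $e^1$. This proves (d).

**3.4.** Consider $Sp_N$ or $SO_N$, and put $c_0=1/2$ or $0$ respectively. On $\mathcal V=\bigoplus_{c\in c_0+\mathbf Z}\Lambda e^c$ define $\Psi^a(z)=\sum_r\Psi_r^az^r$, for $a=\pm1$, by
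$$\Psi^a(z)\,f[X]e^c=z^{ac+1/2}\,\Omega[azX]\,f[X-a/z]\,e^{c+a}.$$
These are free fermions [K, 14.10]. Their only nonzero anticommutators are $\Psi_r^+\Psi^-_{-r}+\Psi^-_{-r}\Psi^+_r=1$, and $\Psi_r^ae^{c_0}=0$ for $r<0$.

Let $u$ have Jordan type $\lambda_1\ge\dots\ge\lambda_l$ of *good parity*: all parts even for $Sp_N$, all odd for $SO_N$. For $Sp_N$ append zeros to make $l$ even. A character $\epsilon$ of the component group in $Sp_N$ or $O_N$ assigns a sign to each part size, with $\epsilon(0)=1$. Put
$$\eta_i=(-1)^{i-1}\epsilon(\lambda_i),\qquad c=c_0+\sum_i\eta_i,\qquad \nu_i=\frac{\lambda_i-1}2-\eta_i\Bigl(c_0+\sum_{j>i}\eta_j\Bigr).$$

The generalized Springer correspondence ([L2, §§12, 13], [LS]) can be stated as follows. The series of $(u,\epsilon)$ is indexed by $k=|c|$, and its cuspidal factor acts on a space of dimension $\lfloor k^2\rfloor$. The bipartition of $E(u,\epsilon)$ has rows $\nu^\pm=(\nu_i)_{\eta_i=\pm1}$, exchanged if $c<0$. Adding a fixed staircase to each row gives entries $x_1>\dots>x_l$. For all bipartitions with these row lengths, the dimension of the Springer fibre is $\sum_{i<j}\min(x_i,x_j)$ plus a constant.

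Let $Q[X]\in\Lambda$ record $Q(u,\epsilon)$ as in 3.3. If $c=0$ and $N>0$, first induce from type $D$ to type $B$. Put
$$\Psi(\lambda,\epsilon)=\Psi^{\eta_1}_{\lambda_1/2}\cdots\Psi^{\eta_l}_{\lambda_l/2}\,e^{c_0}.$$
The next lemma is an elliptic form of Shoji's raising operator formula; compare [Sh], [W3], [La].

**Lemma 3.5.** *If $c\neq0$, then $\Psi(\lambda,\epsilon)=Q[\operatorname{sgn}(c)X]e^c$. If $c=0$ and $N>0$, then $\Psi(\lambda,\epsilon)+\Psi(\lambda,-\epsilon)=Q[X]e^0$.*

Suppose $c>0$. Commuting the factors of the $\Psi^{\eta_i}(z_i)$ produces $\prod_{i<j}(1-z_j/z_i)^{\eta_i\eta_j}$. The factors with $\eta_i=\eta_j$ give the Jacobi–Trudi determinants. Hence
$$\Psi(\lambda,\epsilon)=\prod_{i<j,\ \eta_i\ne\eta_j}(1-R_{ij})^{-1}\,s_{\nu^+}[X]s_{\nu^-}[-X]\,e^c,$$
where $R_{ij}$ raises $\nu_i$ and lowers $\nu_j$ by $1$. Straightening a Schur function only applies further raising operators. So every nonzero term other than the first has entries $x'$ with
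$$\sum_{i<j}\min(x'_i,x'_j)\le\sum_i(i-1)x'_i<\sum_i(i-1)x_i.$$

Let $\Lambda'$ be spanned by the images of the $E(u',\epsilon')$ in this series with $d_{u'}<d_u$. By the inequality and 2.1(a), the two sides of the lemma differ by an element of $\Lambda'$.

By 2.1(a), $\Lambda'$ is also spanned by the images of the corresponding $Q(u',\epsilon')$. By 2.1(b), these vanish unless $u'$ has good parity. By induction on $d_u$, the remaining ones are products $\Psi(\lambda',\epsilon')$.

The form of 2.1(b) is the Hall inner product, so $Q[X]\perp\Lambda'$. Nonzero fermion products with different $\lambda$ are distinct Schur functions up to sign, so $\Psi(\lambda,\epsilon)\perp\Lambda'$ as well. The difference is therefore zero.

For $c<0$ replace $X$ by $-X$. For $c=0$ use the same argument after symmetrizing under $X\mapsto-X$. ∎

**3.6.** Let $G$ have type $B$, $C$ or $D$, so that $G^*$ maps onto $Sp_N$ or $SO_N$. Let $\xi$ be elliptic. Then $s$ and $h$ have eigenvalues $\pm1$. On the joint eigenspace with eigenvalues $(a,a')$, the Jordan type $\lambda^{aa'}$ of $u$ has distinct parts of good parity.

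For $Sp_N$ append a zero where necessary to make all four lengths even. For $SO_N$, the elements $s,h$ lie in a common maximal torus. So all four lengths are even, except that of $\lambda^{++}$ when $N$ is odd.

Each maximal $H$ has two classical factors, one at each end of the affine diagram. Thus $\mathcal E\otimes\mathcal E$ maps to the cuspidal functions of the maximal $H$; denote this map also by $[\ ]$. Embed $\mathcal V\otimes\mathcal V$ in $\mathcal E\otimes\mathcal E$ by
$$f_+e^{c_+}\otimes f_-e^{c_-}\longmapsto f_+[X'+X'']\,f_-[X'-X'']\ e^{c_++c_-}\otimes e^{c_+-c_-}.\tag{a}$$
Put $\alpha=\Psi^++\Psi^-$ and $\beta=\Psi^+-\Psi^-$. Let $\tau=(-1)^{\lfloor c_+\rfloor}$, and define
$$\chi_1=\alpha\otimes1,\qquad\chi_2=i\beta\otimes1,\qquad\chi_3=\tau\otimes\alpha,\qquad\chi_4=\tau\otimes i\beta.$$
The anticommutator of $\chi_{j,r}$ and $\chi_{j',r'}$ is $2\delta_{jj'}\delta_{r,-r'}$. Write $\chi_j[\lambda]=\chi_{j,\lambda_1/2}\chi_{j,\lambda_2/2}\cdots$, and set
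$$\Xi(\xi)=\chi_1[\lambda^{++}]\,\chi_2[\lambda^{+-}]\,\chi_3[\lambda^{-+}]\,\chi_4[\lambda^{--}],\qquad v_0=e^{c_0}\otimes e^{c_0}.$$
We show:

(b) $\bigl(\overline{r_H(\xi)}\bigr)_H=\kappa\,[\Xi(\xi)v_0]$, where $\kappa$ depends only on $G$.

Let $k_\pm$ and $Q_\pm$ be attached to a character $\rho$ on the two eigenspaces of $s$. Suppose that $k_+\ge k_-$; otherwise exchange the roles of the two eigenspaces. The matching in [L4, §7] assigns to $\rho$ the cuspidal symbols of defects $k_++k_-$ and $k_+-k_-$ at the two ends of the diagram. The relative affine Weyl group lies in $\mathbf Z^m\rtimes W(B_m)$, where $W(B_m)$ belongs to the end of larger defect. At the point $s$ of 2.2(a), the basis vectors of $\mathbf Z^m$ act by $1$ on the coordinates of $Q_+$ and by $-1$ on those of $Q_-$.

A negative cycle has even translation sum at the first end and odd translation sum at the second. So the induced character is recorded by $Q_+[X_1+X_2]Q_-[X_1-X_2]$, where $X_1$ belongs to the end of larger defect. Since $\iota$ acts by $f[X]e^d\mapsto f[-X]e^{-d}$, this is the image under (a) of the vectors in Lemma 3.5, for any signs of $c_\pm$.

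For $Sp_N$ each $\rho$ gives one vector. For $SO_N$, sum over the extensions of $\rho$ to the component groups in the two full orthogonal groups. This gives twice the restriction of $V_{u,s,\rho}$, including both positions of the two defects when they differ. (If $k_+=k_-=0$, the factor $2$ comes from restricting from type $B$ to type $D$.) Characters nontrivial on the centre give a defect $\equiv2\bmod4$ and contribute nothing. The twist by $\operatorname{sgn}$ contributes $(-1)^{\operatorname{rank}G}$, since the cuspidal symbols involved have even rank.

It remains to compute $\sum_\epsilon\epsilon(h)\Psi(\lambda,\epsilon)$ on one eigenspace of $s$. We may sum over independent signs for all the parts. Indeed, the extra terms contain either a repeated fermion or $\Psi_0^+e^{1/2}=0$. The $j$-th factor then becomes $\alpha_{\lambda_j/2}$ or $(-1)^{j-1}\beta_{\lambda_j/2}$, according as $h$ is $1$ or $-1$ on that block.

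Suppose the $\beta$'s are in positions $j_1<\dots<j_t$; here $t$ is even. Moving them to the left, we get the total sign
$$(-1)^{\sum_k(j_k-1)+\sum_k(j_k-k)}=(-1)^{t(t-1)/2}=i^t.$$
The second eigenspace has an even number of parts, so the factors $\tau$ cancel. This proves (b).

**Proposition 3.7.** *If $G$ is classical, then $(F)$ holds.*

By induction on the rank, Lemma 2.4 and 3.3(a), the function $r_H(\xi^*)-Fr_H(\xi)$ vanishes for nonmaximal $H$ and is cuspidal for maximal $H$. By 2.3 we may assume that $\xi$ is elliptic. In type $A$ this means that $u$ is regular and $s,h$ are central, and both sides are the Steinberg character.

In the other types, write $\mathsf B',\mathsf C'$ and $\mathsf B'',\mathsf C''$ for the operators on the two factors of $\mathcal E\otimes\mathcal E$. The coefficient of $z^{-n}$ in $\frac12\beta(z)\alpha(z)$ is $c$ for $n=0$ and $n\,\partial/\partial p_n$ for $n>0$. By 3.3(b) and 3.6(a),
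$$\mathsf C'=\Psi^+\otimes\Psi^++\Psi^-\otimes\Psi^-,\qquad \mathsf C''=\Psi^+\otimes\Psi^-+\Psi^-\otimes\Psi^+.$$
Hence, on taking coefficients of $z^{-n}$,
$$\mathsf B'=\tfrac i2(\chi_1\chi_2+\chi_3\chi_4),\qquad \mathsf B''=\tfrac i2(\chi_1\chi_2-\chi_3\chi_4),$$
$$i\mathsf C'\tau=\tfrac i2(\chi_1\chi_3-\chi_2\chi_4),\qquad i\mathsf C''\tau=\tfrac i2(\chi_1\chi_3+\chi_2\chi_4).$$

Let $\omega$ be a product of balanced words on the two factors. Since $\tau$ commutes with the $\mathsf B$'s and anticommutes with the $\mathsf C$'s, replacing every $\mathsf C$ by $i\mathsf C\tau$ does not change $\omega$. Consider the automorphism of the anticommutation relations
$$g:\ (\chi_1,\chi_2,\chi_3,\chi_4)\longmapsto(\chi_1,\chi_3,\chi_2,-\chi_4).$$
It takes $\omega$ to $\omega^\dagger$. It takes $\Xi(\xi)$ to $\Xi(\xi^*)$, because the last three partitions have even length.

In $\omega\,\Xi(\xi)v_0$, move all $\chi_{j,r}$ with $r<0$ to the right, where they kill $v_0$. This uses only the anticommutation relations, so it commutes with $g$. In each remaining monomial, the numbers of factors $\chi_1,\dots,\chi_4$ either have the same parities as in $\Xi(\xi)$ or all have the opposite parities. The only monomials that contribute in rank $0$ are therefore:

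- $1$ in type $D$;
- $\chi_{1,1/2}$ in type $C$;
- $1$ and $\chi_{1,0}\chi_{2,0}\chi_{3,0}\chi_{4,0}$ in type $B$.

All of these are fixed by $g$. By 3.6(b) and 3.3(c),
$$\operatorname{ev}(\omega^\dagger r_H(\xi^*))=\operatorname{ev}(\omega\, r_H(\xi))=\operatorname{ev}(\omega^\dagger Fr_H(\xi)).$$
Now apply 3.3(d) to both factors. ∎

## 4. Exceptional groups

**4.1.** In this section $G$ is exceptional, and we assume $(U)$ in smaller rank. We use Ciubotaru's theorem [C, §1]:

(a) $Fr_H(\xi)=r_H(\xi^*)$ if $P_H$ is hyperspecial and $\xi$ is elliptic.

For $w\in W_H$ put $\delta(x)(w)=(r_H(x),R_w)-b(x^*)(w)$. This is a $W$-invariant function on the elements of finite order in $W'$, and $(U)$ says that $\delta=0$. By Lemma 2.4 it is supported on the elliptic elements of the maximal $W_H$. By 2.3 it vanishes for nonelliptic triples, since $R_w$ is cuspidal for elliptic $w$. By (a) it vanishes on hyperspecial $W_H$.

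For functions on the elements of finite order, put
$$(f,f')_e=\sum_{H\text{ maximal}}|W_H|^{-1}\sum_{w\in W_H\text{ elliptic}}f(w)\overline{f'(w)}.$$

**Lemma 4.2.** *Suppose that $\Pi(x)$ is a combination of Iwahori-spherical representations and that $\delta(x^*)=0$. Then $(\delta(x'),b(x))_e=0$ for every $x'$.*

Let $J(x')$ be the function $w\mapsto(r_H(x'),R_w)$ on elliptic elements. Modulo the radical of $\langle\,,\rangle$, the map $J$ is a contraction of Hilbert spaces. By hypothesis and 2.3,
$$\|Jx^*\|=\|b(x)\|_e=\|x\|=\|x^*\|.$$
Hence the positive operator $1-J^*J$ kills $x^*$. It follows that
$$(Jx',b(x))_e=(Jx',Jx^*)_e=\langle x',x^*\rangle=\langle x'^*,x\rangle=(b(x'^*),b(x))_e.\qquad∎$$

Regard $W_H$ as the Weyl group of a complex adjoint group, of type $C$ when there is a choice. For a unipotent element $v$ of that group, let $d'_v$ be the dimension of the Springer fibre of its Spaltenstein dual. Let $S^k$ be the $k$-th symmetric power of the reflection representation. In the next lemma all $Q(v,\rho)$ belong to the ordinary Springer series.

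**Lemma 4.3.** *(a) Let $y$ be a class function on $W_H$, supported on elliptic elements and orthogonal to all $E$ with $a'(E)>n$. Then $y$ is a combination of the functions $\det(1-w)Q(v,\rho)$ with $v$ quasi-distinguished and $d'_v\le n$.*

*(b) $S^k$ is a combination of the $Q(v,\rho)$ with $d_v\le k$. For quasi-distinguished $v$, the number $\{Q(v,1),S^k\}$ is zero for $k<d_v$ and positive for $k=d_v$.*

We prove (a). A constituent $E$ of $Q(v,\rho)$ is attached to a class $v_1\ge v$. The special class $v_2$ of its family satisfies $v_2\ge v_1$ by [GM]. Duality reverses the closure order, so $a'(E)=d'_{v_2}\ge d'_v$. Thus $y/\det(1-w)$ is orthogonal, for $\{\,,\}$, to all $Q(v,\rho)$ with $d'_v>n$. Now use 2.1(a),(b).

We prove (b). By [BM], $E(v,\rho)$ does not occur in $S^k$ for $k<d_v$. For $k=d_v$ it occurs only when $\rho=1$, and then once. Use 2.1(a),(b) again. ∎

**4.4.** We need some facts about unipotent classes. They can be read from [Ca, Chapter 13] and [Som], or computed from partitions in the classical cases. The table gives the quasi-distinguished class with least $d'_v$, and the next value of $d'_v$.

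| type | $v$ | $d_v$ | $d'_v$ | next |
|---|---|---|---|---|
| $A_m$ | regular | 0 | $m(m+1)/2$ | none |
| $C_3$ | $(4,2)$ | 1 | 4 | 9 |
| $C_4$ | $(4,2,2)$ | 3 | 5 | 6 |
| $D_5$ | $(5,3,1,1)$ | 3 | 7 | 13 |
| $D_6$ | $(5,3,3,1)$ | 5 | 9 | 10 |
| $D_8$ | $(5,5,3,3)$ | 9 | 13 | 18 |
| $E_6$ | $D_4(a_1)$ | 7 | 7 | 15 |
| $E_7$ | $A_4+A_1$ | 11 | 11 | 16 |

Put $n_0=1,4,7,9,16$ for $G_2,F_4,E_6,E_7,E_8$. Both $d_v$ and $d'_v$ are additive over simple factors. Going through the affine diagrams gives:

(a) For nonhyperspecial maximal $H$, a quasi-distinguished $v$ with $d'_v\le n_0$ exists only when $G=E_8$ and $H=D_5A_3,\ E_6A_2,\ D_8,\ E_7A_1$. It is then unique, and $(d_v,d'_v)=(3,13),(7,10),(9,13),(11,12)$ respectively.

Next consider a semisimple centralizer $G_s^*$ and a quasi-distinguished class $v$ in it. Let $u$ be the $G^*$-class containing $v$.

(b) We have $d_u\le n_0$ except in the following cases.

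- For $E_8$: the same four pairs as in (a), with $d_v=3,7,9,11$.
- For $E_7$: the regular class in $A_3A_3A_1$, the classes $(5,5,1,1)$ and $(5,3,3,1)$ in $D_6A_1$ (regular in $A_1$), and $A_4+A_1$ in $E_7$. Here $d_v=0,4,5,11$ and $d_u=11,11,13,11$.

For each $v$ listed in (a) or (b), the adjoint component group has exactly one class with $\det(1-a)\ne0$. So, on elliptic elements, every $Q(v,\rho)$ is a multiple of $Q(v,1)$.

**Proposition 4.5.** *$(U)$ holds for $G$.*

We first show, by induction on $n\le n_0$, that $y=\delta(\xi)$ vanishes for elliptic $\xi$ with $d_u=n$. By Lemma 2.5, applied to $\xi$ and $\xi^*$, the restriction of $y$ to each maximal $W_H$ satisfies the hypothesis of 4.3(a). By 4.1(a) and 4.4(a), $y=0$ unless $G=E_8$. In that case $y$ is given by functions $c_v\det(1-w)Q(v,1)$ on four groups $W_H$, with $c_v=0$ unless $d'_v\le n$.

Suppose some $c_v\ne0$, and take the one with $k=d_v$ least. Then $k<d'_v\le n$. Pull $\operatorname{sgn}\otimes S^k$ back from $\bar W$ to $W$. By 4.3(b) it equals $b(x)$, where $\Pi(x)$ is Iwahori-spherical and $x$ involves only triples $(u',1,h')$ with $d_{u'}\le k$. By induction and Lemma 4.2,
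$$0=(y,\operatorname{sgn}\otimes S^k)_e=\pm c_v\{Q(v,1),S^k\}.$$
The other terms vanish because the four values of $d_v$ are distinct. This contradicts 4.3(b).

By 4.4(b), only $E_7$ and $E_8$ remain. The characters of the modules 2.2(a) in the Iwahori component span the $W$-invariant functions on elliptic elements. Those belonging to different $u$ are orthogonal. By Lemma 4.2, every $\delta(\xi)$ therefore lies in the span $\mathcal N$ of the elliptic parts of the four characters in 4.4(b).

Restriction of $\mathcal N$ to $\bar W$ is injective. Indeed, the four functions restrict, up to sign, to $\operatorname{Ind}_{\bar W_s}^{\bar W}Q(v,1)$, and
$$\{\operatorname{Ind}_{\bar W_s}^{\bar W}Q(v,1),S^k\}=\{Q(v,1),S^k\}.$$
Since the four values of $d_v$ are distinct, 4.3(b) gives linear independence. Now 4.1(a) shows that $\delta=0$. ∎

In type $E_7$ the last step needs 4.1(a) only for the triple $(u,s,1)$ with $u=A_4+A_1$ and $s$ of type $A_3A_3A_1$. To see this, let $y_0$ be $\phi_{512,11}-\phi_{512,12}$ on the hyperspecial $W_H$ and zero on the other maximal ones. It is supported on elliptic elements and lies in $\mathcal N$ by Lemma 2.5. By 4.3(a), with $n\le13$, and the injectivity above, every $\delta(\xi)$ is a multiple of $y_0$. Since $(y_0,b(u,1,s))_e\ne0$, Lemma 4.2 shows that the multiple is zero.

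**Proposition 4.6.** *$(F)$ holds for $G$.*

Let $T$ act on $\mathcal U_H$ by the roots of unity in the Frobenius eigenvalues [L1, 11.2]. It is constant on Harish-Chandra series. It equals $1$ on the principal series and $-1$ on the series of $B_2$ and $D_4$. On the series of $E_6$, respectively $E_7$, it takes the two primitive third, respectively fourth, roots of unity.

We first show:

(a) $FT^{\pm1}Fp=T^{\pm1}Fp$.

A family with group $\Gamma$ has a basis $\sigma(x,y)=\sum_\rho\operatorname{tr}(y^{-1},\rho)\sigma_{x,\rho}$, indexed by the classes of commuting pairs in $\Gamma$. Apart from the three exceptional families of $E_7$ and $E_8$,
$$F\sigma(x,y)=\sigma(y,x),\qquad T\sigma(x,y)=\sigma(x,x^{-1}y).$$
Here $\Gamma$ is a symmetric group of degree at most $5$. The labels $(x,\rho)$ of the principal series have $\rho(x)=1$, and such $\rho$ are real. Also $(x,y)$ is conjugate to $(x^{-1},y^{-1})$. Hence $f(x,y)=p\sigma(x,y)$ has the three symmetries of 2.2(c). Any function with these symmetries satisfies
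$$f(x^{-k}y,x)=f(y^{-k}x,y)\qquad(k=\pm1).\tag{b}$$
Thus $pFT^kF=pFT^k$, and (a) follows by taking adjoints. In an exceptional family $\Gamma=\{1,g\}$, and the image of $T^{\pm1}Fp$ is spanned by the $F$-fixed vectors $\sigma(1,1)$ and $\sigma(g,g)$. This proves (a).

Let $\mathcal U_H^0$ be the sum of the images of $p$, $Fp$, $TFp$ and $T^{-1}Fp$. It is $F$-stable by (a). We show:

(c) $\mathcal U_H^0=\mathcal U_H$ unless $H$ has type $G_2$, $F_4$ or $E_8$.

In the other cases $\Gamma$ is $1$, $S_2$ or $S_3$. A family has at most three members outside the principal series. They have distinct $T$-eigenvalues, and each occurs in the Fourier transform of the special character. A Vandermonde determinant gives (c).

Harish-Chandra induction commutes with $T$, and with $F$ on the principal series. So in every case $\mathcal U_H^0$ contains all properly induced functions.

Put $D=r_H(\xi^*)-Fr_H(\xi)$. If $H$ has type $G_2$, $F_4$ or $E_8$, we may assume by 4.1(a) that $\xi$ is not elliptic. Then only the series listed at the start of the proof occur.

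In these series the scalar $\rho(s)$ is the scalar by which $s$ acts on the cuspidal local system. For $B_2$, $D_4$, $E_6$, $E_7$ this system lies on a group of type $2A_1$, $4A_1$, $3A_2$, $2A_3A_1$, and the scalar has order $2,2,3,4$. It takes inverse values on conjugate series. Hence, after replacing $T$ by $T^{-1}$ on some families if necessary, $Tr_H(u,s,h)=r_H(u,s,s^{-1}h)$. This replacement does not change $\mathcal U_H^0$.

By Proposition 4.5, $pD=pFD=0$. For $k=\pm1$, the same proposition, 2.2(c) and (b) give
$$pFT^kD=pFT^k\bigl(r_H(\xi^*)-r_H(\xi)\bigr)=b(u,h^{-k}s,h)-b(u,s^{-k}h,s)=0.$$
Thus $D\perp\mathcal U_H^0$, and we are done when (c) applies. In the remaining cases $\xi$ is nonelliptic. By 2.3, both $r_H(\xi)$ and $r_H(\xi^*)$ are then sums of properly induced functions. So $D\in\mathcal U_H^0$, and $D=0$. ∎

## 5. The character formula

We can now assemble the results of §§3 and 4.

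**Theorem 5.1.** *Let $G$ be a split simple adjoint group over $K$, and let $(u,s,h)$ be any triple.*

*(a) For every parahoric subgroup $P$,*
$$F\bigl(\Pi(u,s,h)^{U_P}\bigr)=\Pi(u,h,s)^{U_P}.$$

*(b) Let $\gamma\in G(K)$ be compact very regular, and let $w\in W'$ belong to the class attached to its torus in [KL, 2.5]. Then*
$$\phi_{\Pi(u,s,h)}(\gamma)=b(u,h,s)(w).$$
*Equivalently, if $h_a$ is a semisimple representative of $a\in A(su)$, then*
$$\phi_{V_{u,s,\rho}}(\gamma)=\frac1{|A(su)|}\sum_{a\in A(su)}\operatorname{tr}(a,\rho)\,b(u,h_a,s)(w).$$

Assertion $(U)$ follows by induction on the rank from Propositions 3.7 and 4.5. Then (a) follows from Propositions 3.7 and 4.6.

We prove (b). By [KL, 3.7, 4.5], $\phi_V(\gamma)=(V^{U_H},R_w)$, where $w$ and $H$ are chosen so that $w$ is elliptic in $W_H$. Both sides are additive in $V$. Therefore
$$\phi_{\Pi(\xi)}(\gamma)=(pFr_H(\xi))(w)=(p\,r_H(\xi^*))(w)=b(\xi^*)(w).$$
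The second formula follows from the orthogonality relations for $A(su)$. ∎

**Corollary 5.2.** *The formula conjectured in [KL, 5.2(a)] holds.*

Let $u$ be distinguished and let $\Gamma=\Gamma_u$. In the notation of [KL, 5.2], we have $b(u,h,y)=\sum_{r'}\operatorname{tr}(y^{-1},r')\tau_{A_{h,r'}}$, summed over the $r'$ with $(h,r')\in M'(\Gamma)$. Hence
$$\phi_{V_{u,y,r}}=\frac1{|Z_\Gamma(y)|}\sum_{h\in Z_\Gamma(y)}\ \sum_{r'}\operatorname{tr}(h,r)\operatorname{tr}(y^{-1},r')\,\tau_{A_{h,r'}}.$$
Collect the conjugate pairs $(h,r')$. The coefficient of $\tau_{A_{y',r'}}$ becomes the entry $\{(y,r),(y',r')\}$ of the matrix in [L1, 4.14]. ∎

## 6. Examples and comments

**6.1.** Let $G=G_2$ and let $u$ be subregular, so that $\Gamma_u=S_3$. Let $g$ be a transposition. In the notation of [KL, 5.3], the triples $(u,g,1)$ and $(u,g,g)$ give $\phi_{V'}+\phi_{S'}=\tau_A$ and $\phi_{V'}-\phi_{S'}=\tau_{A'}$. These agree with the values found there.

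**6.2.** Taking $h=1$ in 5.1(b) gives
$$\sum_\rho\dim\rho\cdot\phi_{V_{u,s,\rho}}(\gamma)=\operatorname{sgn}(\bar w)\operatorname{tr}\bigl(s\bar w,H^*(\mathcal B_u)\bigr).$$
The right side depends only on the class of $\bar w$ in $\bar W$. So this sum is constant on stable classes of compact very regular elements. We do not prove that it is a stable distribution.

**6.3.** Let $\gamma$ be any regular elliptic element contained in a parahoric subgroup. The Schneider–Stuhler formula [SS, III.4] and 5.1(a) give
$$\phi_{\Pi(\xi)}(\gamma)=\sum_{P\ni\gamma}(-1)^{d(P)}\,F\bigl(\Pi(\xi^*)^{U_P}\bigr)(\gamma),$$
where $d(P)$ is the dimension of the facet of $P$. On these elements, this is an extension of the kind asked for in [KL, 5.4].

**6.4.** The conjectures of [ACR1], [ACR2] also concern nonadjoint groups, inner forms, and the nonidentity components of maximal compact subgroups. Theorem 5.1 does not cover these.
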